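\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cW}{{\cal W}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lim}{Lim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

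\begin{document}

\title{Formation of zonal jets in the randomly forced hyperviscous $\beta$-plane equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quasi-geostrophic equation on the periodic $\beta$-plane,
$$
(*)\qquad \om_t+\rho\,u\cdot\nabla\om+\beta\psi_x+\big(\alpha-\kappa\Delta+(-\Delta)^p\big)\om=\lan\text{random force}\ran,\qquad p\ge3 .
$$
The force injects power $G$ in non-zonal modes with wavenumbers of order $N$, and contains a zonal seed of small amplitude $\sigma$. We take $\rho=N^{2p}$, $\beta=bN^{2p+2}$ and let $N\to\infty$, so that the Rossby number vanishes. In this limit we derive from $(*)$ the kinetic equation for Rossby waves coupled with a zonal flow, and prove that all stationary solutions become zonal. Next we let $b\to0$ and remove a seed which is white in latitude. The stationary measures then concentrate on the minimisers of an explicit functional. There is a threshold $G_*$: below it the limiting flow is at rest, and above it the flow consists of non-trivial zonal jets. For large $G$ the jets have energy of order $G$ and receive the fraction $1-O(1/\log G)$ of the power injected at small scales, while the enstrophy is dissipated at wavenumbers much larger than $N$.
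\end{abstract}

\section{Introduction}
\subsection{Equations}
A fluid on the $\beta$-plane which is stirred randomly at small scales organises itself into large east--west currents, the {\it zonal jets}. The force does not have to push the jets: they draw their energy from the small scales. Since the work of Rhines \cite{Rh} this has been observed in many simulations (e.g.\ \cite{VM,SY}), and it is a standard model for the bands of the giant planets. The purpose of this paper is to prove, in a definite asymptotic regime, that it happens for the full nonlinear equation.

On the torus $\T=\R/2\pi L\Z\times S^1$, where $S^1=\R/2\pi\Z$ and $L>0$ is arbitrary, we consider
\be\label{eq}
d\om+(\rho\,u\cdot\nabla\om+\beta\psi_x+D\om)\,dt=d\xi,\qquad
\om=\Delta\psi,\quad u=(u_1,u_2)=(-\psi_y,\psi_x).
\ee
All the fields have zero mean, and
$$
D=\alpha-\kappa\Delta+(-\Delta)^p,\qquad \alpha,\kappa\ge0,\quad p\in\N,\ \ p\ge3 .
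$$
This is the equation studied by Kuksin and Maiocchi \cite{KM}, with zero Froude number and with a hyperviscous term added to the Ekman damping and the viscosity. The {\it zonal flow} $U(t,y)$ is the average of $u_1$ in $x$.

Let $\Gamma=L^{-1}\Z\times\Z$, and let $w_k$, $k\in\Gamma\setminus\{0\}$, be complex Wiener processes with $\E|w_k(t)|^2=t$, independent except for the relations $w_{-k}=\bar w_k$. The force is
\be\label{force}
\xi=\sum_{k}\Big(\frac GL\,q\big(k/N\big)\Big)^{1/2}w_k(t)e^{ik\cdot\bx}-\sigma\p_yW^\Lambda,\qquad
W^\Lambda=\sum_{0<|l|\le\Lambda}w_{(0,l)}(t)e^{ily}.
\ee
Here $q\in C_0^\infty(\R^2)$ is even and non-negative, and
\be\label{q}
\supp q\subset\{k_-\le|k_x|\le k_+\}\ \text{ with }k_->0,\qquad \tfrac12\int q(k)|k|^{-2}dk=1 .
\ee
The first part of $\xi$ is statistically homogeneous, has no zonal component, and acts on wavenumbers of order $N$. Its power tends to $G$ as $N\to\infty$. The second part is a {\it seed}. By itself it would create a zonal flow with energy $O(\sigma^2)$, uniformly in $\Lambda\in\N$, and we will send $\sigma$ to zero.

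We fix $b>0$ and choose
\be\label{scaling}
\rho=N^{2p},\qquad \beta=bN^{2p+2},\qquad N\to\infty .
\ee
Then the Rossby number $\rho/\beta=(bN^2)^{-1}$ tends to zero. A Rossby wave with wavenumber $N$ is sheared by a jet of size one in a time $\rho^{-1}$, is damped in a time $N^{-2p}$, and crosses the torus in a time $N^2/\beta$. Under \eqref{scaling} these three times are comparable.

In \cite{KM} the limit $\beta\to\infty$ is taken with $\rho$ and the force fixed. For typical $L$ the zonal modes of the limiting system are autonomous Ornstein--Uhlenbeck processes, so they get no energy from the waves. That paper asks whether energy is transferred across scales when the domain is large compared with the forcing scale. For a deterministic force, Al-Jaboori and Wirosoetisno \cite{AW} proved that solutions become zonal as $\beta\to\infty$, but there the limiting zonal flow is driven directly by the zonal part of the force. Sufficient conditions for the dual cascade in the stochastic 2d Navier--Stokes equations are given in \cite{BCPW}; for the $\beta$-plane see \cite{CHS}. Condensation bounds for a Galerkin model with additional random stirring are obtained in \cite{SW}.

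The physical theory of jets starts from the quasilinear closure, in which the interaction of the waves with each other is dropped \cite{FI,SY}. Bouchet, Nardini and Tangarife \cite{BNT} obtained this closure by formal stochastic averaging. For short waves it reduces to a kinetic equation of Liouville type \cite{MN,SDM,Pa}. We are not aware of an earlier derivation of such a closure from \eqref{eq} with control of the errors, nor of a proof that a homogeneous small-scale force sustains jets in \eqref{eq}.

\subsection{Effective equation and main results}
Let $\cP=S^1\times(\R^2\setminus\{0\})$, and let $V\in C^2(S^1)$. Short Rossby waves on the zonal flow $V$ travel along the {\it rays}
\be\label{rays}
\dot y=2b\,k_xk_y|k|^{-4},\qquad \dot k_y=-k_xV'(y),\qquad \dot k_x=0 .
\ee
For the ray issued from $(y,k)$ put $e_s=\exp\big(-2\int_0^s|k(s')|^{2p}ds'\big)$, and define a measure $n_b[V]$ on $\cP$ by
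\be\label{n}
\int a\,dn_b[V]=\int_{S^1}\int_{\R^2}q(k)\int_0^\infty a\big(y(s),k(s)\big)\,e_s\,ds\,dk\,\frac{dy}{2\pi}.
\ee
Its density $n(y,k)$ with respect to $dk\,dy/2\pi$ solves the {\it wave kinetic equation}
\be\label{wke}
2b\,k_xk_y|k|^{-4}\,\p_yn-k_xV'(y)\,\p_{k_y}n=q-2|k|^{2p}n .
\ee
The {\it effective equation} for the zonal flow is
\be\label{eff}
dV=\big(-DV-G\,\p_y\Sigma_b[V]\big)dt+\sigma\,dW^\Lambda,\qquad
\Sigma_b[V](y)=-\int\frac{k_xk_y}{|k|^4}\,n(y,k)\,dk .
\ee
The function $G\Sigma_b[V]$ is the Reynolds stress.

To compare a solution of \eqref{eq} with $n_b$ we use its Wigner functional. A {\it symbol} is a finite sum $a=\sum_{m\in\Gamma}a_m(k)e^{im\cdot\bx}$ with $a_m\in C_0^\infty(\R^2\setminus\{0\})$. It is {\it zonal} if it does not depend on $x$. We write $h=1/N$ and set
$$
\cW_t[a]=h^{2-2p}\sum_{m,k}a_m(hk)\,\om_k(t)\,\bar\om_{k+m}(t).
$$
Let $\lan\cdot\ran$ denote the mean over the torus. For a stationary solution we consider the mean power $\Pi$ which the nonlinearity delivers to the zonal flow, and the fraction $\eta_R$ of the enstrophy which is dissipated at wavenumbers below $RN$:
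$$
\Pi=\rho\,\E\lan U'u_1u_2\ran,\qquad
\eta_R=\frac{\E\sum_{|k|\le RN}D(k)|\om_k|^2}{\E\sum_kD(k)|\om_k|^2}.
$$

\begin{theorem}\label{t1}
Fix $b,G>0$, $\sigma\ge0$ and $\Lambda\in\N$. Let $u^N$ be solutions of \eqref{eq}--\eqref{scaling} such that $\sup_N\E\|u^N(0)\|_p^2<\infty$. This condition holds for all stationary solutions.

i) For any $T>0$ and any zonal symbol $a$,
\be\label{loc}
\cW_t[a]-G\int a\,dn_b[U^N(t)]\to0\quad\text{in measure on }\Omega\times[0,T].
\ee
The laws of $U^N$ are tight in $C([0,T];H^{-1})\cap L^2(0,T;C^2)$, and each limit point is the law of a weak solution of \eqref{eff}.

ii) If the solutions $u^N$ are stationary, then $\E\|u^N-(U^N,0)\|^2\to0$. Any subsequence has a further subsequence along which $U^N$ converges in law to a stationary solution $V$ of \eqref{eff}, $U^N(0)\to V(0)$ in law in $C^2$, and
$$
\Pi\to G\,\E\lan V'\Sigma_b[V]\ran,\qquad \limsup\eta_R\le CR^2\big(1-\E\lan V'\Sigma_b[V]\ran\big),
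$$
where $C=2/\int q$.
\end{theorem}

No non-resonance condition is imposed on $L$.

When $b=0$ the rays do not move in $y$, and the stress is a function of the local shear: $\Sigma_0[V]=f(V')$, where
\be\label{f}
f(S)=-\int q(k)\int_0^\infty\frac{k_xk_y(s)}{|k(s)|^4}\,e_s\,ds\,dk,\qquad k(s)=(k_x,k_y-k_xSs).
\ee
In this case the drift in \eqref{eff} is minus the $L^2$-gradient of
$$
\Phi_G(V)=\tfrac12\lan VDV\ran-G\lan F(V')\ran,\qquad F(S)=\int_0^Sf .
$$
Let $\cM_G$ be the set of minimisers of $\Phi_G$ in $H^p(S^1)$, and let
$$
G_*=\inf\Big\{\frac{\lan VDV\ran}{2\lan F(V')\ran}\ :\ V\in H^p(S^1),\ \lan F(V')\ran>0\Big\}.
$$
For a quantity $X$ depending on a stationary solution of \eqref{eq} we write
$$
\Lim X=\limsup_{\sigma\to0}\ \limsup_{b\to0,\ \Lambda\to\infty}\ \limsup_{N\to\infty}\ \sup X,
$$
where the supremum is taken over all stationary solutions. Our main result is the following.

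\begin{theorem}\label{t2}
Let $q$ be any spectrum satisfying \eqref{q}.

i) For all $G>0$ and $\delta>0$,
$$
\Lim\,\E\|u-(U,0)\|^2=0,\qquad \Lim\,\PP\big\{\dist_{C^1}(U,\cM_G)\ge\delta\big\}=0 .
$$

ii) We have $0<G_*<\infty$. If $G<G_*$, then $\cM_G=\{0\}$. If $G>G_*$, then $\cM_G$ is a compact set which does not contain zero.

iii) There are $c,C,G_0>0$ such that for $G\ge G_0$ every $V\in\cM_G$ satisfies $cG\le\|V\|^2\le CG$, and
$$
\Lim\Big|\frac\Pi G-1\Big|\le\frac C{\log G},\qquad \Lim\,\eta_R\le\frac{CR^2}{\log G}\quad\forall R>0 .
$$
\end{theorem}

So above the threshold every stationary solution is, with high probability, close to a non-trivial zonal flow whose amplitude does not vanish with the seed. For large $G$ almost all the power injected at wavenumber $N$ goes to the jets, and almost all the enstrophy goes to much higher wavenumbers. For the hyperviscous equation this answers the question of \cite{KM} on the transfer of energy across scales.

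The seed in Theorem~\ref{t2} acts on many zonal modes. If the state of rest is linearly unstable, a seed on the lowest mode, with arbitrarily small total power $\sigma^2$, already triggers the jets.

\begin{theorem}\label{t3}
Let $\Lambda=1$ and $Gf'(0)>\alpha+\kappa+1$. There is $c>0$ such that for all $\sigma\in(0,1]$ and any choice of stationary solutions
$$
\liminf_{b\to0}\liminf_{N\to\infty}\E\|U\|^2\ge c,\qquad
\liminf_{b\to0}\liminf_{N\to\infty}\Pi\ge c-\sigma^2 .
$$
\end{theorem}

Differentiating \eqref{f}, one sees that $f'(0)>0$ if $q$ is supported close enough to the axis $k_y=0$.

The system \eqref{wke}, \eqref{eff} comes from the physical papers quoted above. With friction as the only dissipation it is ill-behaved at small scales \cite{Pa}; here $D$ regularises it. A local stress law analogous to \eqref{f} was computed by Woillez and Bouchet \cite{WB}. The relation ``stress $=$ power/shear'', proposed in \cite{La,WB}, is proved in Section~\ref{s.t2} for the minimisers with large $G$, outside a small set of latitudes. A Cahn--Hilliard equation for jets was derived formally by Manfroi and Young \cite{MY}.

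We stress the limits of our results. The proof needs $p\ge3$ and does not cover ordinary viscosity alone. The limits in Theorems~\ref{t2} and~\ref{t3} are taken in the order written, and we do not treat $\sigma=0$ there. We do not claim uniqueness for \eqref{eff} when $b>0$. Finally, the energy passes from the waves to the jets directly, so we obtain neither a power-law inertial range nor the Rhines scaling for the width of the jets.

The main difficulty is that the a priori estimates allow large-scale Rossby waves of size one. Their contribution to the equation for $U$ has size $\rho$, and it must be controlled during $\rho$ turnover times. We remove it by replacing the Fourier coefficients of $U$ with Casimir functionals, which the nonlinearity conserves exactly (Section~\ref{s.cas}). This is the idea behind the non-acceleration theorems of geophysics, cf.\ \cite{MS}. The force on the zonal flow then turns out to be given by the local dissipation of enstrophy. We identify the latter by a semiclassical argument on short time intervals (Section~\ref{s.proof}). Only at the end does the energy balance show that large-scale waves are absent in the stationary regime.

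\medskip
\noindent{\bf Notation.} We write $\bx=(x,y)$ and $v=\sum v_ke^{ik\cdot\bx}$. The space $H^s$ consists of real functions with zero mean, on $\T$ or on $S^1$, and has the norm $\|v\|_s^2=\sum|k|^{2s}|v_k|^2$. We set $\|\cdot\|=\|\cdot\|_0$, and $|\cdot|_\infty$ is the sup-norm. The symbol of $D$ is $D(k)$, and $P_J$ is the projection on the modes with $|k|\le J$. The probability space is $\Omega$, and initial data are independent of the future of the noise. We write $X_N=O_P(c_N)$ if the variables $X_N/c_N$ are tight, and $X_N=o_P(1)$ if $X_N\to0$ in probability. Constants never depend on $N$. In Sections \ref{s.prel}, \ref{s.av} and \ref{s.proof} the assumptions of Theorem~\ref{t1} are in force, and the index $N$ is dropped.

\section{Preliminaries}\label{s.prel}
\subsection{A priori estimates}
Write $\xi=\sum d_kw_ke^{ik\cdot\bx}$. The numbers $d_k$ are bounded uniformly in $k$ and $N$, and vanish for $|k|>C/h$. As $N\to\infty$,
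\be\label{B}
B_0:=\sum|d_k|^2|k|^{-2}\to2G+2\sigma^2\Lambda,\qquad h^2B_1:=h^2\sum|d_k|^2\to2m_0,\quad m_0:=\frac G2\int q .
\ee
For fixed $N$ the basic theory of \eqref{eq} is the same as for the 2d Navier--Stokes equations \cite[Ch.~2]{KS}. The Cauchy problem is well posed, solutions are smooth in $\bx$ for $t>0$, and stationary measures exist. Ito's formula gives
\begin{align}
\|u(t)\|^2+2\int_0^t\lan u\cdot Du\ran\,dt'&=\|u(0)\|^2+B_0t+M_0(t),\label{en}\\
\|\om(t)\|^2+2\int_0^t\lan\om D\om\ran\,dt'&=\|\om(0)\|^2+B_1t+M_1(t),\label{ens}
\end{align}
where $M_0$ and $M_1$ are martingales with $d[M_0]\le C\|u\|^2dt$ and $d[M_1]\le C\|\om\|^2dt$. Hence for every $T$
\be\label{apr}
\E\sup_{t\le T}\|u\|^2+\E\int_0^T\|u\|_p^2\,dt\le C_T,\qquad
\limsup_{N\to\infty}\E\int_0^Th^2\lan\om D\om\ran\,dt\le m_0T .
\ee
For a stationary solution all moments of the energy are finite, and
\be\label{bal}
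\E\lan u\cdot Du\ran=B_0/2,\qquad \E\lan\om D\om\ran=B_1/2 .
\ee
In particular, $\E\|u\|_p^2\le C$.

\begin{lemma}\label{l.sup}
For each $T$ we have $\sup_{t\le T}\|\om\|=O_P(h^{-1/4})$ and $\sup_{t\le T}|\om|_\infty=O_P(h^{-7/4})$.
\end{lemma}
\begin{proof}
Let $m=h^{-1/4}$. Since $\|\om\|^2\le m^2\|u\|^2+m^{-2p}\lan\om D\om\ran$, relation \eqref{ens} shows that $Y=\|\om\|^2-M_1$ satisfies
$$
\dot Y\le B_1-2m^{2p}\big(Y+M_1-m^2\|u\|^2\big).
$$
So $Y\le Y(0)+\sup|M_1|+m^2\sup\|u\|^2+B_1m^{-2p}$ on $[0,T]$. By \eqref{apr}, $\sup|M_1|$ and $\sup\|u\|$ are $O_P(1)$. Also $B_1m^{-2p}\le Ch^{-1/2}$, because $p\ge3$. This proves the first estimate.

Now let $m_1=h^{-3/2}$. We have $\sum_{|k|\le m_1}|\om_k|\le Cm_1\|\om\|$. For small $h$ the modes with $|k|>m_1$ are not forced, and $|(u\cdot\nabla\om)_k|\le|k|\,\|u\|\,\|\om\|$. By Duhamel's formula these modes satisfy
$$
|\om_k(t)|\le|\om_k(0)|+\rho|k|^{1-2p}\sup_{t\le T}\|u\|\,\|\om\| .
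$$
It remains to note that $\sum|\om_k(0)|\le C\|u(0)\|_p$ and $\rho\sum_{|k|>m_1}|k|^{1-2p}\le Ch^{p-9/2}\le Ch^{-3/2}$.
\end{proof}

\subsection{Casimirs and the zonal flow}\label{s.cas}
The Fourier coefficients in $y$ of the rescaled enstrophy dissipation are
$$
\cD_l=h^2\lan e^{-ily}\om D\om\ran=h^2\sum_kD(k)\,\om_k\,\bar\om_{k-(0,l)},\qquad l\in\Z .
$$
By the Cauchy--Schwarz inequality, $|\cD_l|\le C_l\cD_0$.

\begin{lemma}\label{l.cas}
For every $l\ne0$ and $T>0$, uniformly in $t\le T$,
$$
U_l(t)=U_l(0)-\int_0^t\big(D(l)U_l+b^{-1}\cD_l\big)dt'+\sigma W^\Lambda_l(t)+o_P(1),
$$
where $D(l)=D((0,l))$.
\end{lemma}
\begin{proof}
Let $\eps=\rho/\beta=h^2/b$ and $\theta=y+\eps\om$. By \eqref{eq},
$$
d\theta+\rho\,u\cdot\nabla\theta\,dt=\eps(-D\om\,dt+d\xi).
$$
The function $e^{-il\theta}$ is periodic, so $\lan u\cdot\nabla e^{-il\theta}\ran=0$. The noise has the same variance $B_1t$ at every point. Therefore the functional $Z=\frac i{l\eps}\lan e^{-il\theta}\ran$ satisfies
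\be\label{Z}
dZ=-\lan e^{-il\theta}D\om\ran\,dt+\lan e^{-il\theta}d\xi\ran-\tfrac12l^2\eps^2B_1Z\,dt .
\ee
Taylor's formula gives $|Z|\le\|\om\|$ and $|Z-\om_{(0,l)}|\le|l|\eps\|\om\|^2$. By Lemma~\ref{l.sup}, $Z-\om_{(0,l)}$ and the integral of the last term in \eqref{Z} are $o_P(1)$, uniformly in $t\le T$. The stochastic integral in \eqref{Z} differs from $\xi_{(0,l)}=-il\sigma W_l^\Lambda$ by a martingale with quadratic variation at most $C\eps^2\int\|\om\|^2dt=o_P(1)$.

To treat the first term, put $g(z)=e^{-ilz}-1+ilz$. Then
$$
-\lan e^{-il\theta}D\om\ran=-D(l)\om_{(0,l)}+ilb^{-1}\cD_l-\lan e^{-ily}g(\eps\om)D\om\ran .
$$
Since $g(0)=g'(0)=0$, Moser's estimate \cite[Ch.~13, \S3]{Ta} bounds the Sobolev norm of order $p$ of $g(v)$ by $C|v|_\infty\|v\|_p$, provided that $|v|_\infty\le1$. By Lemma~\ref{l.sup}, $\eps\sup_{t\le T}|\om|_\infty=O_P(h^{1/4})$. So, with probability tending to one,
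$$
\int_0^T|\lan e^{-ily}g(\eps\om)D\om\ran|\,dt\le C\,\eps\sup_{t\le T}|\om|_\infty\int_0^T\eps\|\om\|_p^2\,dt .
$$
The last integral is $O_P(1)$ by \eqref{apr}, so the right-hand side is $o_P(1)$. The lemma follows, because $\om_{(0,l)}=-ilU_l$.
\end{proof}

\subsection{Study of the rays}
The system \eqref{rays} preserves the Lebesgue measure and the quantities
\be\label{int}
k_x\quad\text{and}\quad V(y)-b|k|^{-2}.
\ee
Its flow on $\cP$ is complete. The rays which enter \eqref{n} satisfy $|k(s)|\ge k_-$, so $e_s\le\exp(-2k_-^{2p}s)$. In the next lemma $b\ge0$, and for $b=0$ we also allow $V\in C^1$.

\begin{lemma}\label{l.rays}
i) The measure $n_b[V]$ is supported in $\{k_-\le|k_x|\le k_+\}$, and $\int2|k|^{2p}dn_b[V]=\int q$. As $R\to\infty$, $\int_{|k|>R}|k|^{2p}dn_b[V]\to0$ uniformly for $V$ in bounded subsets of $C^1$.

ii) $|\Sigma_b[V]|_\infty\le C$, where $C$ is independent of $b$ and $V$.

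iii) For $l\ne0$,
\be\label{ident}
\int e^{-ily}|k|^{2p}dn_b[V]=b\,(\p_y\Sigma_b[V])_l,\qquad
\lan V'\Sigma_b[V]\ran=1-\int|k|^{2p-2}dn_b[V].
\ee
In particular, $\lan V'\Sigma_b[V]\ran$ is bounded uniformly in $b$ and $V$.

iv) Let $b_j\to b$ and $V_j\to V$ in $C^1$. Then $\int a\,dn_{b_j}[V_j]\to\int a\,dn_b[V]$ for every $a$ which is bounded and continuous on $\{|k_x|\ge k_-\}$. In particular, $\Sigma_{b_j}[V_j]\to\Sigma_b[V]$ weakly in $L^2$.
\end{lemma}
\begin{proof}
Assertion i) follows from the identity $\int_s^\infty2|k(s')|^{2p}e_{s'}\,ds'=e_s$ and the bound $|k(s)|\le C(1+s|V'|_\infty)$.

The density of $n_b[V]$ is
$$
n(y,k)=\int_0^\infty q(k(-s))\exp\Big(-2\int_{-s}^0|k(s')|^{2p}ds'\Big)ds\le\frac{\max q}{2k_-^{2p}}.
$$
Since $\int|k_xk_y||k|^{-4}dk_y=|k_x|^{-1}$, this implies ii).

To get iii), differentiate in $s$ the functions $e^{-ily(s)}e_s$ and $|k(s)|^{-2}e_s$. The derivatives are the values along the ray of
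$$
\big(-2ilb\,k_xk_y|k|^{-4}-2|k|^{2p}\big)e^{-ily}e_s\quad\text{and}\quad\big(2k_xk_y|k|^{-4}V'(y)-2|k|^{2p-2}\big)e_s .
$$
Now integrate against $q(k)\,ds\,dk\,dy/2\pi$ and use \eqref{q}.

Under the assumptions of iv) the rays converge locally uniformly in $s$, since the limiting system \eqref{rays} has unique solutions. So iv) follows by dominated convergence, together with ii).
\end{proof}

\section{Averaging for equation \eqref{eq}}\label{s.av}
\subsection{Local equilibrium of the waves}
The key step is the following lemma. We prove it in Section~\ref{s.proof}.

\begin{lemma}\label{l.key}
The convergence \eqref{loc} holds for every zonal symbol $a$ and every $T>0$.
\end{lemma}

The total dissipation is known from \eqref{apr}. This allows us to pass from compactly supported symbols to the dissipation itself.

\begin{corollary}\label{c.diss}
For every $l\in\Z$,
$$
\E\int_0^T\Big|\cD_l-G\int e^{-ily}|k|^{2p}dn_b[U(t)]\Big|\,dt\to0 .
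$$
The contribution of the modes with $k_x=0$ to $\E\int_0^T\cD_0\,dt$ tends to zero.
\end{corollary}
\begin{proof}
We work on $\Omega\times[0,T]$ with the normalised product measure. Take $\chi\in C_0^\infty(\{k_x\ne0\})$ with $0\le\chi\le1$, and let $\cD_l^\chi$ be the sum defining $\cD_l$ with the factor $\chi(hk)$ inserted. Then
$$
\cD^\chi_l=\cW[\chi|k|^{2p}e^{-ily}]+O(h^2\|u\|_p^2).
$$
By Lemma~\ref{l.key}, $\cD_l^\chi-G\int\chi e^{-ily}|k|^{2p}dn_b[U]\to0$ in measure. By \eqref{apr} the variables $\|U\|_p$ are tight. So Lemma~\ref{l.rays} i) shows that $\int(1-\chi)|k|^{2p}dn_b[U]\to0$ in measure as $\chi\uparrow1$, uniformly in $N$.

Since $\cD_0\ge\cD_0^\chi\ge0$, it follows that $(m_0-\cD_0)_+\to0$ in measure, hence in $L^1$. Together with the second estimate in \eqref{apr} this gives $\cD_0\to m_0$ in $L^1$. Consequently the variables $\cD_l$ are uniformly integrable, and $\cD_0-\cD_0^\chi$ tends to zero in $L^1$ when first $N\to\infty$ and then $\chi\uparrow1$. This proves the last assertion. The first one follows from the bound $|\cD_l-\cD_l^\chi|\le C_l(\cD_0-\cD_0^\chi)^{1/2}\cD_0^{1/2}$.
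\end{proof}

\subsection{The initial-value problem}
We prove Theorem~\ref{t1} i). By Lemma~\ref{l.cas}, Corollary~\ref{c.diss} and \eqref{ident}, for each $l\ne0$ and uniformly in $t\le T$,
\be\label{almost}
U_l(t)=U_l(0)-\int_0^t\big(D(l)U_l+G(\p_y\Sigma_b[U])_l\big)dt'+\sigma W_l^\Lambda(t)+o_P(1).
\ee
The integrand is bounded by $C_l(1+\|u\|)$, so each $U_l$ is tight in $C[0,T]$. By \eqref{apr}, $U$ is bounded in probability in $L^\infty(0,T;H^0)\cap L^2(0,T;H^p)$. The embedding $H^p(S^1)\subset C^2$ is compact, so $U$ is tight in $C([0,T];H^{-1})\cap L^2(0,T;C^2)$.

Let $(V,W)$ be a limit in law of $(U,W^\Lambda)$ along a subsequence. By Lemma~\ref{l.rays} ii), iv) we can pass to the limit in \eqref{almost}. The increments of $W$ are independent of the past of $(V,W)$, since this is true before the limit. Hence $V$ is a weak solution of \eqref{eff}. \qed

\subsection{Stationary solutions}
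Now we prove Theorem~\ref{t1} ii). By a diagonal argument, along a subsequence $U$ converges in law on each interval $[0,T]$ to a stationary solution $V$ of \eqref{eff}. Since $\E\|U\|_p^2\le C$, we have $U(0)\to V(0)$ in law in $C^2$, and $\E\|V\|_p^2\le C$. Denote
$$
X=G\,\E\int|k|^{2p-2}dn_b[V]=G-G\,\E\lan V'\Sigma_b[V]\ran ,
$$
where we used \eqref{ident}. Ito's formula for $\|V\|^2$ gives
\be\label{balV}
\E\lan VDV\ran=G\,\E\lan V'\Sigma_b[V]\ran+\sigma^2\Lambda=G-X+\sigma^2\Lambda .
\ee

Let $\tilde u=u-(U,0)$ and $c=\min_{k\ne0}D(k)>0$. For $\chi$ as in the proof of Corollary~\ref{c.diss},
$$
\lan\tilde u\cdot D\tilde u\ran-c\|\tilde u\|^2\ge\sum\chi(hk)(D(k)-c)|u_k|^2\ge\cW[\chi|k|^{2p-2}]-C_\chi h^{2p}\|u\|_p^2 .
$$
By stationarity, \eqref{loc} holds in probability at each fixed time. Using Fatou's lemma and then letting $\chi\uparrow1$, we get
\be\label{fatou}
\liminf\E\big(\lan\tilde u\cdot D\tilde u\ran-c\|\tilde u\|^2\big)\ge X,\qquad\liminf\E\lan UDU\ran\ge\E\lan VDV\ran .
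\ee
On the other hand, by \eqref{B}, \eqref{bal} and \eqref{balV},
$$
\E\lan\tilde u\cdot D\tilde u\ran+\E\lan UDU\ran\to G+\sigma^2\Lambda=X+\E\lan VDV\ran .
$$
This is compatible with \eqref{fatou} only if
$$
\E\|\tilde u\|^2\to0,\qquad\E\lan\tilde u\cdot D\tilde u\ran\to X,\qquad\E\lan UDU\ran\to\E\lan VDV\ran .
$$
The first limit is the same for all subsequences, so it holds for the whole sequence.

Ito's formula for $\|U\|^2$ shows that $\Pi=\E\lan UDU\ran-\sigma^2\Lambda$. Hence $\Pi\to G-X$. Finally,
$$
h^2\sum_{|k|\le RN,\ k_x\ne0}D(k)|\om_k|^2\le R^2\lan\tilde u\cdot D\tilde u\ran ,
$$
and the zonal modes do not contribute, by Corollary~\ref{c.diss}. So $\limsup\eta_R\le R^2X/m_0$. \qed

\section{Jets}
\subsection{The local stress}
\begin{lemma}\label{l.f}
The function $f$ is $C^2$-smooth, and $f,f',f''$ are bounded. Moreover,
$$
0\le1-Sf(S)\le C(1+|S|)^{-2/(2p+1)},\qquad F(S)=\log(1+|S|)+O(1).
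$$
\end{lemma}
\begin{proof}
Write $e_s=e^{-A_s}$. On the rays in \eqref{f} we have $|k(s)|\ge k_-$ and $|\p_Sk(s)|\le k_+s$. So for $j\le2$ the $j$-th derivative in $S$ of $k_xk_y(s)|k(s)|^{-4}$ is $O(s^j)$, and that of $A_s$ is $O(s^jA_s)$. Since $A_s\ge2k_-^{2p}s$, the $j$-th derivative of the integrand in \eqref{f} is $O(s^j\exp(-k_-^{2p}s))$. This proves the first assertion.

Differentiating $|k(s)|^{-2}e_s$ as in the proof of \eqref{ident}, we obtain
$$
1-Sf(S)=\int q(k)\int_0^\infty|k(s)|^{2p-2}e_s\,ds\,dk\ge0 .
$$
A ray spends a time at most $2R/(k_-|S|)$ in the disc $\{|k|\le R\}$. The rest of the ray contributes at most $\frac12R^{-2}$ to the inner integral. So $1-Sf(S)\le C(R^{2p-1}|S|^{-1}+R^{-2})$, and for $|S|\ge1$ we take $R=|S|^{1/(2p+1)}$. The estimate for $F$ follows by integration.
\end{proof}

\subsection{The limit $b\to0$}
For $\Lambda\in\N\cup\{\infty\}$ consider the equation
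\be\label{local}
dV=\big(-DV-G\,\p_yf(V')\big)dt+\sigma\,dW^\Lambda=-\nabla\Phi_G(V)\,dt+\sigma\,dW^\Lambda .
\ee
Here $W^\infty$ is the cylindrical Wiener process in $H^0(S^1)$. Since $f$ is Lipschitz, the nonlinearity is globally Lipschitz from $H^1$ to $H^{-1}$. So \eqref{local} is well posed in $H^0$ and defines a Markov process. The difference $v$ of two solutions with the same noise satisfies
\be\label{lip}
\tfrac12\tfrac d{dt}\|v\|^2\le-\|v\|_p^2+C\|v\|_1^2\le-\tfrac12\|v\|_p^2+C_1\|v\|^2 .
\ee

\begin{lemma}\label{l.b0}
Fix $G,\sigma>0$. Let $V_j$ be stationary solutions of \eqref{eff} with $b=b_j\to0$ and $\Lambda=\Lambda_j\to\Lambda_0\in\N\cup\{\infty\}$. Then there is a stationary solution $V$ of \eqref{local} with $\Lambda=\Lambda_0$ such that, along a subsequence, $V_j(0)\to V(0)$ in law in $H^2$ and
$$
\E\lan V_j'\,\Sigma_{b_j}[V_j]\ran\to\E\lan V'f(V')\ran .
$$
\end{lemma}
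\begin{proof}
We have
$$
V_j(t)=e^{-tD}V_j(0)+\sigma\int_0^te^{-(t-t')D}dW^{\Lambda_j}-G\int_0^te^{-(t-t')D}\p_y\Sigma_{b_j}[V_j]\,dt'.
$$
The mean square of the $H^{9/4}$-norm of the second term is at most $C\sum_l|l|^{9/2-2p}<\infty$. The third term is bounded in $H^{9/4}$ uniformly in $t$ and $j$, by Lemma~\ref{l.rays} ii). Letting $t\to\infty$ and using stationarity, we get $\E\|V_j(0)\|_{9/4}^2\le C$.

So $V_j(0)$ is tight in $H^2\subset C^1$. By the equation each Fourier coefficient of $V_j$ is tight in $C[0,T]$, and hence $V_j$ is tight in $L^2(0,T;H^2)$. By Lemma~\ref{l.rays} ii)--iv) with $b=0$ we can pass to the limit in the equation and in the bounded quantity $\lan V_j'\Sigma_{b_j}[V_j]\ran$.
\end{proof}

Let $\gamma_\sigma$ be the centred Gaussian measure on $H^2(S^1)$ whose covariance, with respect to the scalar product of $H^0$, is $\frac12\sigma^2D^{-1}$. Define the probability measure
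$$
\mu_\sigma(dV)=c_\sigma\exp\big(2G\sigma^{-2}\lan F(V')\ran\big)\,\gamma_\sigma(dV).
$$

\begin{lemma}\label{l.gibbs}
The measure $\mu_\sigma$ is the only stationary measure of \eqref{local} with $\Lambda=\infty$. The set $\cM_G$ is non-empty and compact in $H^2$, and $\mu_\sigma\{\dist_{H^2}(V,\cM_G)\ge\delta\}\to0$ as $\sigma\to0$, for each $\delta>0$.
\end{lemma}
\begin{proof}
Replace $F(V')$ by $F(P_JV')$ in $\Phi_G$. Then \eqref{local} splits into a finite-dimensional gradient diffusion and an Ornstein--Uhlenbeck process, so the corresponding modification of $\mu_\sigma$ is stationary. As $J\to\infty$ these measures converge to $\mu_\sigma$ in variation, because $F$ is Lipschitz. The solutions converge by the estimate leading to \eqref{lip}. So $\mu_\sigma$ is stationary.

For uniqueness we use asymptotic coupling, as in \cite{HMS}. Let $V$ solve \eqref{local} with $V(0)=V_0$. Let $\tilde V$ start from $\tilde V_0$ and solve \eqref{local} with the same noise and the additional drift $(C_1+1)(V-\tilde V)$. By \eqref{lip}, $\|V-\tilde V\|\le e^{-t}\|V_0-\tilde V_0\|$. So the additional drift is bounded in $L^2(0,\infty;H^0)$ by a non-random constant. By Girsanov's theorem the law of $\tilde V$ on $[0,\infty)$ is equivalent to that of the solution of \eqref{local} starting from $\tilde V_0$. Choose $V_0$ and $\tilde V_0$ typical for two ergodic stationary measures. Then Birkhoff's theorem shows that these measures give the same integral to each bounded Lipschitz function, so they coincide.

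As $\sigma\to0$, the measures $\gamma_\sigma$ satisfy the large deviation principle in $H^2$ with speed $\sigma^{-2}$ and rate function $\lan VDV\ran$ \cite[Ch.~12]{DZ}. The functional $\lan F(V')\ran$ is Lipschitz on $H^2$. So Varadhan's lemma \cite[\S4.3]{DeZ} applies, and $\mu_\sigma$ satisfies the large deviation principle with rate function $2(\Phi_G-\min\Phi_G)$. The sublevel sets of $\Phi_G$ are compact in $H^2$, and the remaining assertions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{t2}}\label{s.t2}
The first relation in i) is contained in Theorem~\ref{t1}. By that theorem and Lemmas \ref{l.b0} and \ref{l.gibbs}, when first $N\to\infty$ and then $b\to0$, $\Lambda\to\infty$, the law of $U$ converges to $\mu_\sigma$ weakly in $C^1$, and
\be\label{Pi}
\Pi/G\to\int\lan V'f(V')\ran\,\mu_\sigma(dV).
\ee
This holds for any choice of stationary solutions. So the second relation in i) follows from Lemma~\ref{l.gibbs}.

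Since $\lan V'\ran=0$ and $f'$ is bounded, $|\lan F(V')\ran|\le C\|V\|_1^2$. Hence $G_*>0$. Since $F(S)\to\infty$ as $|S|\to\infty$, we have $G_*<\infty$. If $G<G_*$, then $\Phi_G(V)>0=\Phi_G(0)$ for all $V\ne0$. If $G>G_*$, then $\min\Phi_G<0$. This proves ii).

Now let $V\in\cM_G$ with $G$ large. The constants below do not depend on $G$. The derivative of $\Phi_G(sV)$ vanishes at $s=1$, so by Lemma~\ref{l.f}
\be\label{up}
\|V\|_p^2\le\lan VDV\ran=G\lan V'f(V')\ran\le G .
\ee
In particular, $\|V\|^2\le G$ and $1+|V'|\le C_2\sqrt G$. Next,
$$
-G\lan F(V')\ran\le\Phi_G(V)\le\Phi_G(\sqrt G\sin y)\le CG-\tfrac12G\log G ,
$$
and therefore
\be\label{low}
\lan\log(1+|V'|)\ran\ge\tfrac12\log G-C .
\ee
By Jensen's inequality $\|V\|_1\ge c\sqrt G$. Since $\|V\|_1\le\|V\|^{1-1/p}\|V\|_p^{1/p}$, estimate \eqref{up} gives $\|V\|^2\ge cG$.

The function $\log(C_2\sqrt G)-\log(1+|V'|)$ is non-negative, and by \eqref{low} its mean is at most $C$. So the set $\{y:|V'(y)|\le G^{1/4}\}$ has measure at most $C/\log G$. Outside this set Lemma~\ref{l.f} gives
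$$
f(V')=\frac{1+O(G^{-1/(4p+2)})}{V'} .
$$
Hence $0\le1-\lan V'f(V')\ran\le C/\log G$ for all $V\in\cM_G$. The functional $\lan V'f(V')\ran$ is bounded and continuous on $C^1$. So the estimate for $\Pi$ follows from \eqref{Pi} and Lemma~\ref{l.gibbs}. The estimate for $\eta_R$ then follows from Theorem~\ref{t1} ii). \qed

\subsection{Proof of Theorem~\ref{t3}}
By Theorem~\ref{t1}, Lemma~\ref{l.b0} and Fatou's lemma, it suffices to show that any stationary solution $V$ of \eqref{local} with $\Lambda=1$ satisfies
\be\label{goal}
\E\|V\|^2\ge c,\qquad G\,\E\lan V'f(V')\ran\ge c-\sigma^2 .
\ee
The noise is now smooth in $y$, and $\|\p_yf(V')\|\le C\|V\|_2$. So $V\in C([0,T];H^p)\cap L^2(0,T;H^{2p})$. The energy balance reads
\be\label{bal1}
\E\lan VDV\ran=G\,\E\lan V'f(V')\ran+\sigma^2\le G+1 .
\ee
The noise acts along the orthonormal pair $\sqrt2\cos y$, $\sqrt2\sin y$. So Ito's formula for $\Phi_G(V)$ and stationarity give
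$$
0\le\E\|\nabla\Phi_G(V)\|^2=\sigma^2\big(D(1)-G\,\E\lan f'(V')\ran\big).
$$
Since $\sigma>0$, it follows that
$$
0<f'(0)-D(1)/G\le\E\lan f'(0)-f'(V')\ran\le|f''|_\infty\,\E\|V\|_1 .
$$
Thus $\E\|V\|_1^2$ is bounded below by a positive constant independent of $\sigma$. With \eqref{bal1} this gives the second inequality in \eqref{goal}. The first one follows from \eqref{bal1} by interpolation. \qed

\section{Proof of Lemma~\ref{l.key}}\label{s.proof}
\subsection{The equation for the Wigner functional}
We pass to the fast time $s=\rho t$. Equation \eqref{eq} becomes
\be\label{fast}
d\om_k=\big(-ih^{-1}\lambda(hk)\om_k-(u\cdot\nabla\om)_k-h^{2p}D(k)\om_k\big)ds+h^pd_k\,d\tilde w_k,\qquad\lambda(k)=-\frac{bk_x}{|k|^2},
\ee
where the processes $\tilde w_k$ have the same joint law as the $w_k$. We will often use the bounds
\be\label{tails}
\sum_{|k|\ge r/h}|\om_k|^2\le(h/r)^{2p-2}\|u\|_p^2,\qquad\sum_k|k|^{3/2}|u_k|\le C\|u\|_p .
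\ee
The second one holds because $p\ge3$. By the first one, if the symbol $a$ vanishes for $|k|<r$ and $h$ is small, then
\be\label{Wb}
|\cW[a]|\le Cr^{2-2p}\|u\|_p^2\sum_m|a_m|_\infty .
\ee
For $J\ge1$ put
$$
\cL_Ja=\nabla_kH\cdot\nabla_\bx a-\nabla_\bx H\cdot\nabla_ka-2|k|^{2p}a,\qquad H(\bx,k)=\lambda(k)+k\cdot P_Ju(\bx).
$$

\begin{lemma}\label{l.wig}
For any symbol $a$, any $J\ge1$ and all sufficiently small $h$,
$$
d\cW[a]=\Big(\cW[\cL_Ja]+G\int qa_0\,dk+{\cal R}\Big)ds+dM,
$$
where $|{\cal R}|\le C_a(J^{-1}+h^{1/2})(1+\|u\|_p^3)$ and $M$ is a local martingale with $d[M]\le C_ah^2\|u\|_p^2\,ds$.
\end{lemma}
\begin{proof}
We may assume that $a=a_m(k)e^{im\cdot\bx}$ with $\supp a_m\subset\{4r\le|k|\le1/r\}$, and that $h|m|\le r$, $hJ\le r$. Apply Ito's formula to $\cW[a]$, using \eqref{fast}.

The linear terms multiply $\om_k\bar\om_{k+m}$ by
$$
ih^{-1}\big(\lambda(hk+hm)-\lambda(hk)\big)-h^{2p}\big(D(k)+D(k+m)\big)=im\cdot\nabla\lambda(hk)-2|hk|^{2p}+O(h).
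$$
The Ito correction vanishes if $m\ne0$. For $m=0$ it is the Riemann sum $GL^{-1}h^2\sum(qa_0)(hk)=G\int qa_0\,dk+O(h)$. By \eqref{tails} the quadratic variation of the martingale grows at a rate at most $Ch^{4-4p}\cdot h^{2p}\cdot h^{2p-2}\|u\|_p^2=Ch^2\|u\|_p^2$.

Since the operator $u\cdot\nabla$ is skew-symmetric, the nonlinear term contributes
\be\label{tri}
h^{2-2p}\sum_{j,k}c(j,k)\,\om_k\,\bar\om_{k'},\qquad k'=k+m+j,
\ee
where
$$
c(j,k)=i\,u_j\cdot(k+m)\,a_m(hk)-i\,(u_j\cdot k)\,a_m(hk+hj).
$$

{\it The terms with $|j|\le r/h$.} If $c(j,k)\ne0$, then $|k|,|k'|\ge2r/h$ and $|k|\le C/h$. By Taylor's formula
$$
c(j,k)=i(u_j\cdot m)\,a_m(hk)-i(u_j\cdot hk)\,j\cdot\nabla a_m(hk)+O(h|j|^2|u_j|).
$$
For $|j|\le J$ the two main terms give exactly the part of $\cW[\cL_Ja]$ which contains $P_Ju$. By \eqref{tails} the main terms with $|j|>J$ and all the remainders contribute to \eqref{tri} at most
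$$
C\|u\|_p^2\Big(\sum_{|j|>J}|j||u_j|+h\sum_{|j|\le r/h}|j|^2|u_j|\Big)\le C(J^{-1}+h^{1/2})\|u\|_p^3 .
$$

{\it The terms with $|j|>r/h$.} Here we estimate the two parts of $c(j,k)$ separately, using that $u_j\cdot j=0$. In the first part $4r/h\le|k|\le C/h$, and $u_j\cdot(k+m)=u_j\cdot k'$. So this part is bounded by
$$
C|u_j|\min(h^{-1},|k'|)\le Ch^{-1/2}|k'|^{1/2}|u_j| .
$$
We apply the Cauchy--Schwarz inequality to the sum in $j$ with $k'$ fixed, and then sum in $k'$. By \eqref{tails} the contribution to \eqref{tri} is at most
$$
Ch^{2-2p}\,h^{-1/2}\Big(\sum_{|j|>r/h}|u_j|^2\Big)^{1/2}\Big(\sum_{|k|\ge r/h}|\om_k|^2\Big)^{1/2}\sum_{k'}|k'|^{1/2}|\om_{k'}|\le Ch^{1/2}\|u\|_p^3 .
$$
In the second part $|k'|\ge3r/h$, $|k+j|\le C/h$ and $u_j\cdot k=u_j\cdot(k+j)$. So it is bounded by $Ch^{-1/2}|k|^{1/2}|u_j|$, and the same estimate holds with the roles of $k$ and $k'$ exchanged.
\end{proof}

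\subsection{End of the proof}
Let $\tau$ be uniformly distributed on $[0,T]$ and independent of the solution and the noise. Fix $s_*>0$ and consider the solution at the times $t=\tau+h^{2p}s$, $0\le s\le s_*$. From now on $u(s)$, $U(s)$ and $\cW_s$ refer to these times. By \eqref{apr}, if $h^{2p}s_*\le1$, then
\be\label{C0}
\E\|u(s)\|_p^2\le C_0,\qquad0\le s\le s_*,
\ee
where $C_0$ does not depend on $s_*$.

\smallskip
{\it Step 1: a uniform bound.} The standard commutator estimate for the Euler equation \cite[Ch.~17]{Ta} bounds the $H^p$-scalar product of $u\cdot\nabla u$ and $u$ by $C|\nabla u|_\infty\|u\|_p^2\le C\|u\|_p^3$. The $\beta$-term is skew-symmetric in $H^p$, and $h^{2p}\sum|d_k|^2|k|^{2p-2}\le C$. So
$$
d\|u\|_p^2\le C(1+\|u\|_p^3)\,ds+dM,\qquad d[M]\le C\|u\|_p^2\,ds .
$$
By Gronwall's lemma and \eqref{C0},
$$
A^2:=\sup_{s\le s_*}\|u(s)\|_p^2\le\big(\|u(0)\|_p^2+Cs_*+\sup|M|\big)\exp\Big(C\int_0^{s_*}\|u\|_p\,ds\Big)=O_P(1).
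$$
Now \eqref{Wb} and Lemma~\ref{l.wig} with $J=1$ show that for every symbol $a$ the process $s\mapsto\cW_s[a]$ is tight in $C[0,s_*]$.

\smallskip
{\it Step 2: the low modes.} The zonal modes are frozen:
\be\label{frozen}
\sup_{s\le s_*}|U_l(s)-U_l(0)|=o_P(1)\quad\text{for each }l .
\ee
Indeed, apply Lemma~\ref{l.cas} on $[0,T+1]$. By \eqref{apr}, the expectation of the integral of $|U_l|+|\cD_l|$ over $[\tau,\tau+h^{2p}s_*]$ is $O(h^{2p}s_*)$. The increment of $W^\Lambda$ on this interval also tends to zero.

The non-zonal modes oscillate fast. Fix $j$ with $j_x\ne0$. For small $h$ this mode is not forced, and $|h^{-1}\lambda(hj)|=bh^{-2}|j_x||j|^{-2}$. Integrating \eqref{fast}, we get
\be\label{osc}
\sup_{s\le s_*}\Big|\int_0^su_j\,ds'\Big|\le C_jh^2(1+s_*)(1+A^2).
\ee
For any symbol $a'$ the process $\cW_s[a']$ is tight in $C[0,s_*]$, and $|u_j|\le CA$. Approximating $\cW_s[a']$ by step functions, we derive from \eqref{osc} that $\int_0^su_j\cW_{s'}[a']\,ds'=o_P(1)$, uniformly in $s\le s_*$.

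The symbol $\cL_Ja$ is an affine function of the finitely many coefficients $u_j$, $|j|\le J$. So in Lemma~\ref{l.wig} we may drop the non-zonal coefficients and freeze the zonal ones. Denote
$$
\cL^Va=2b\,k_xk_y|k|^{-4}\p_ya-k_xV'\p_{k_y}a-2|k|^{2p}a .
$$
We have shown that for each zonal symbol $a$ and each $J$, uniformly in $s\le s_*$,
\be\label{pre}
\Big|\cW_s[a]-\cW_0[a]-\int_0^s\cW_{s'}\big[\cL^{P_JU(0)}a\big]ds'-sG\int qa_0\,dk\Big|\le\frac{C_as_*}J(1+A^3)+o_P(1).
\ee

\smallskip
{\it Step 3: passage to the limit.} Take any subsequence. By Prokhorov's and Skorokhod's theorems we may pass to a further subsequence and assume that the following objects converge almost surely:
\begin{itemize}
\item $A$ to a finite limit, and $\|u(0)\|_p$ to a limit $A_0$, with $\E A_0^2\le C_0$;
\item $U(0)$ and $U(s_*)$ in $C^2$, to a limit $V$ which is the same for both, by \eqref{frozen};
\item $\cW_s[a]$ uniformly in $s$, for a countable dense set of zonal symbols, and hence by \eqref{Wb} for all of them.
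\end{itemize}
If $\chi\in C_0^\infty(\R^2\setminus\{0\})$ equals one near the supports of the functions $a_m$, then for small $h$ the quantity $\cW[a]$ is the usual Wigner distribution of the function $h^{1-p}\chi(-ih\nabla)\om$. This function is bounded in $L^2$, by \eqref{tails}. Limits of Wigner distributions of bounded families in $L^2$ are non-negative measures \cite[Ch.~5]{Zw}. So $\cW_s[a]\to\int a\,d\nu_s$, where $\nu_s$ is a non-negative Radon measure on $\cP$. By \eqref{tails} the measures $\nu_s$ are bounded on compact sets uniformly in $s$, and
\be\label{mass}
\nu_0\{|k|\ge r\}\le r^{2-2p}A_0^2,\qquad r>0 .
\ee
Letting $N\to\infty$ and then $J\to\infty$ in \eqref{pre}, we obtain
\be\label{liou}
\frac d{ds}\int a\,d\nu_s=\int\cL^Va\,d\nu_s+G\iint qa\,dk\,\frac{dy}{2\pi}.
\ee
By density this relation extends to all $a\in C^1_0(\cP)$. It also extends to test functions which depend on $s$, with the additional term $\int\p_sa\,d\nu_s$.

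\smallskip
{\it Step 4: loss of memory.} Fix a zonal symbol $a$. Since $V\in C^2$, the flow of \eqref{rays} is $C^1$-smooth. So the function
$$
a^s(y,k)=a\big(y(s_*-s),k(s_*-s)\big)\,e_{s_*-s}
$$
is $C^1$-smooth, is compactly supported in $\cP$, and satisfies $\p_sa^s+\cL^Va^s=0$. Inserting it in \eqref{liou}, we find
$$
\int a\,d\nu_{s_*}=\int a^0\,d\nu_0+G\iint q(k)\int_0^{s_*}a\big(y(s),k(s)\big)e_s\,ds\,dk\,\frac{dy}{2\pi}.
$$
We have $|V|_\infty\le CA_0$. By the conservation law \eqref{int}, every ray which meets $\supp a$ stays in $\{|k|\ge r\}$, where $r^{-2}=C_a+CA_0/b$. Hence $a^0$ is supported in this set, and $|a^0|\le|a|_\infty\exp(-2r^{2p}s_*)$. By \eqref{mass} and \eqref{n},
$$
\Big|\int a\,d\nu_{s_*}-G\int a\,dn_b[V]\Big|\le C_a\Big(r^{2-2p}A_0^2\,e^{-2r^{2p}s_*}+e^{-2k_-^{2p}s_*}\Big).
$$
Since $\E A_0^2\le C_0$, the right-hand side tends to zero in probability as $s_*\to\infty$, uniformly with respect to the subsequence. Using Lemma~\ref{l.rays} iv), we conclude that for each $\delta>0$
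$$
\lim_{s_*\to\infty}\limsup_{N\to\infty}\PP\Big\{\Big|\cW_{s_*}[a]-G\int a\,dn_b[U(s_*)]\Big|>\delta\Big\}=0 .
$$
Finally, the laws of $\tau$ and $\tau+h^{2p}s_*$ differ in variation by $O(h^{2p}s_*)$. So the upper limit above does not depend on $s_*$ and equals its value for $s_*=0$. It therefore vanishes, which is \eqref{loc}. \qed

\end{document}
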